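# A Polynomial Kernel for Vertex Planarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a graph can be made planar by deleting at most $k$ vertices has an exact, deterministic kernel of size polynomial in $k$. The best previous result was the 510-approximate kernel of Jansen and Włodarczyk. The main step answers their open problem on exact solution preservers for graphs drawn in a disc. In their framework of lossy kernels, we also improve the factor 510 to 3.

## 1. Introduction

A *solution* for a graph $G$ is a vertex set $S$ such that $G-S$ is planar. Let $\operatorname{mvp}(G)$ be the minimum size of a solution. Vertex Planarization asks whether $\operatorname{mvp}(G)\le k$. It is NP-complete [10] and solvable in time $2^{O(k\log k)}n$ [7].

**Previous results.** Fomin, Lokshtanov, Misra and Saurabh [4] gave polynomial kernels for hitting the minors from any finite family that contains a planar graph. This does not cover $\{K_5,K_{3,3}\}$. For that family, Jansen and Włodarczyk [9] gave a *lossy* polynomial kernel: a $\beta$-approximate solution of the reduced instance lifts to a $510\beta$-approximate solution of the input, with costs capped at $k+1$. The existence of an exact polynomial kernel is called a major open problem in [9], and again in 2026 by Sharma and Włodarczyk [14].

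**New results.** We solve this problem. All algorithms in this paper are deterministic, and "compute" means "compute in polynomial time".

**Theorem 1.** Given $(G,k)$, one can compute $(G',k')$ with $|V(G')|+k'\le\operatorname{poly}(k)$ such that $\operatorname{mvp}(G)\le k$ if and only if $\operatorname{mvp}(G')\le k'$.

A *boundaried graph* $(H,T)$ is a graph with a set $T$ of *terminals*. A *context* for it is a graph $J$ with $V(J)\cap V(H)\subseteq T$. It is a *disc graph* if $H$ is drawn in a closed disc and meets the boundary exactly in $T$. The next theorem answers Open Problem 11.1 of [9].

**Theorem 2.** Given a disc graph $(H,T)$, one can compute $Z^*\subseteq V(H)$ of size $\operatorname{poly}(|T|)$ with the following property. For every context $J$ and every solution $S$ of $J\cup H$, there is a solution $S'$ with $|S'|\le|S|$, $S'\setminus V(H)=S\setminus V(H)$ and $S'\cap V(H)\subseteq Z^*$.

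The proof of Theorem 1 ends with an NP-hardness reduction. Hence $k'$ may exceed $k$, and approximate solutions need not lift. We therefore also improve the theorem of [9] in its original form.

**Theorem 3.** Given $(G,k)$, one can compute a graph $G'$ on $\operatorname{poly}(k)$ vertices such that, with costs capped at $k+1$, every $\beta$-approximate solution of $G'$ lifts in polynomial time to a $\max(\beta,3)$-approximate solution of $G$.

The degrees of the polynomials are large, and we do not optimize them.

**Method and credit.** Section 3 proves a cutting theorem for subgraphs of a plane graph that are optimal Steiner trees up to an additive error per attachment. This is an error-tolerant relative of the Steiner tree sparsifiers of Pilipczuk, Pilipczuk, Sankowski and van Leeuwen [12] and Jansen, Pilipczuk and van Leeuwen [8]. The proof is different, and cuts along breadth-first search paths in the tradition of [11].

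Section 4 shows that an optimal solution in a disc is certified by such a subgraph of the radial graph. It uses a parity argument of the kind known from homological minors [16, 6]. Sections 5 and 6 reduce the general problem to discs. They use exact versions of several reductions from [9], and the near-protrusion idea of [4].

## 2. Tools

**Fact 1** [3, Thm. 3.8]. A *bridge* of a cycle $C$ in $G$ is a chord, or a component of $G-V(C)$ together with its edges to $C$. Two bridges *overlap* if they share three attachments, or have four distinct attachments that alternate around $C$. The graph $G$ is planar if and only if each bridge is planar together with $C$ and the overlap graph is bipartite.

**Fact 2** (Euler's formula). Let $X$ be a vertex set in a planar graph. At most $2|X|$ vertices outside $X$ have three or more neighbours in $X$. The vertices outside $X$ have at most $6|X|$ distinct nonempty neighbourhoods in $X$.

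**Fact 3** (Hanani–Tutte theorem, algebraic form [15, 13]). Fix any linear order on the vertices of a loopless multigraph. The graph is planar if and only if some $\lambda:E\times V\to\mathbb F_2$ satisfies, for all vertex-disjoint edges $e,f$,
$$\sum_{x\in e,\ y\in f}[x<y]=\sum_{y\in f}\lambda(e,y)+\sum_{x\in e}\lambda(f,x).\tag{1}$$
The left side is the crossing parity when the vertices are placed in order on a circle.

Call $(H,T)$ and $(H',T)$ *planarity-equivalent* if, for all contexts $J$ and all $X\subseteq T$, the graphs $(J\cup H)-X$ and $(J\cup H')-X$ are both planar or both nonplanar.

**Fact 4** (finite index of MSO properties; see [2]). For bounded $|T|$ there are finitely many planarity-equivalence classes. A fixed finite set of contexts therefore distinguishes them, so the class of a graph can be computed.

**Fact 5** [5, Lemma 15.13]. If $H$ is planar and $H-Z$ has treewidth at most 5, one can compute a set $Y$ of size $O(|Z|)$ such that every component of $H-Z-Y$ has at most 12 neighbours.

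**Lemma 4.** Let $G_1,G_2$ be loopless multigraphs and $\psi:V(G_1)\to V(G_2)$. Suppose that:

- each $v\in V(G_2)$ is assigned a set $\kappa(v)\subseteq\psi^{-1}(v)$ of odd size;
- each edge $e=vw$ of $G_2$ is assigned a set $\kappa(e)$ of edges of $G_1[\psi^{-1}\{v,w\}]$ whose odd-degree vertices are exactly $\kappa(v)\cup\kappa(w)$.

If $G_1$ is planar, then so is $G_2$.

*Proof.* Order $V(G_2)$, and order $V(G_1)$ so that $\psi$ is monotone. Let $\lambda_1$ solve (1) for $G_1$, and put $\lambda_2(e,v)=\sum_{a\in\kappa(e),\,x\in\kappa(v)}\lambda_1(a,x)$. If $e,f$ are disjoint edges of $G_2$, then every edge of $\kappa(e)$ is disjoint from every edge of $\kappa(f)$. Sum (1) over these pairs. Since every $|\kappa(v)|$ is odd, the result is (1) for $e,f,\lambda_2$. ∎

**Lemma 5.** For every $r$ there is a constant $\gamma(r)$ with the following property. Suppose that $G[U]$ is planar and $|N(U)|\le r$. Then one can compute a planarity-equivalent replacement for $U$ and its incident edges, with at most $\gamma(r)$ new vertices. In every context, solutions convert in both directions in polynomial time without growing.

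*Proof.* Consider boundaried graphs $(K,B)$ with $|B|\le r$, $B$ independent and $K-B$ planar. The *type* of $K$ is the set of pairs $(|S|,\text{ class of }K-S)$ over all $S\subseteq V(K)\setminus B$ with $|S|\le r$. There are finitely many types, and the type can be computed. Replace the given part by a smallest graph of the same type.

If a solution has more than $r$ vertices in $K-B$, exchange them for $B$. Otherwise exchange them for a set that gives the same pair in the other graph. The pair for $S=\emptyset$ gives planarity-equivalence. ∎

## 3. Cutting taut subgraphs

Let $R$ be a connected plane graph and $Z_0$ a nonempty connected vertex set. In this section, distances and "connected sets" refer to $R$. For a subgraph $F$ with $Z_0\subseteq V(F)$, we write $N(\cdot)$ and $N[\cdot]$ for open and closed neighbourhoods in $F$.

Let $c\ge1$ be an integer. Call $F$ *$c$-taut* if
$$|U|\le|Q|+c\,|N(U)|\tag{2}$$
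for every $U\subseteq V(F)\setminus Z_0$ and every nonempty connected set $Q\supseteq N(U)$.

**Theorem 6.** For every fixed $c$ there is a constant $m_0$ such that, given $R$ and $Z_0$, one can compute a set $Z$ of size $\operatorname{poly}(|Z_0|)$ with the following property. Every $c$-taut $F$ has a set $Y$ with $Z_0\subseteq Y\subseteq Z\cap V(F)$ such that each component of $F-Y$ has at most $m_0$ neighbours in $F$.

The algorithm repeats the following operation, which does not depend on $F$.

**Lemma 7.** Let $Z$ be connected and $1\le s\le\min(D,|Z|)$. Call a vertex *shallow* if its distance from $Z$ is at most $D$, and *low* if that distance is less than $s$. One can compute a connected set $Z'\supseteq Z$ with $|Z'|\le25(D/s)|Z|$, and a partition of $V(R)\setminus Z'$ into *cells*, each either *plain* or a *lens*, such that:

1. No edge with two shallow ends joins different cells.
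2. The low vertices of $Z'$ adjacent to shallow vertices of a given cell are covered by connected sets of size at most $3s$. One set suffices for a plain cell, and two for a lens.
3. All $R$-neighbours of a given lens lie in a connected subset of $Z'$ of size at most $8D$.

*Proof.* Extend a spanning tree of $R[Z]$ by a breadth-first search forest rooted at $Z$. The *root path* of a vertex is its forest path to $Z$.

Walk around the resulting spanning tree. Record a *position*, labelled by the current vertex, whenever the walk arrives at a vertex or passes an end of a non-tree edge. The positions form a circle, and the non-tree edges form noncrossing chords with distinct ends. Call a chord shallow if both its ends have shallow labels. For $v\notin Z$, the positions labelled by $v$ and its descendants form an interval $I(v)$.

Cut the circle at arrival positions with labels in $Z$ into $q\le3|Z|/s$ *arcs*, each traversing at most $s$ tree edges of $R[Z]$. The labels from $Z$ in one arc form a connected set of size at most $s+1$.

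The pairs of distinct arcs joined by shallow chords form an outerplanar graph, so there are at most $2q$ such pairs. For each pair, these chords are linearly ordered. Cut also at the ends of the first and the last of them. Let $Z'$ consist of $Z$ and the root paths of all cut positions. Then $|Z'|\le|Z|+8qD\le25(D/s)|Z|$.

Call the closed intervals between consecutive cut positions *sectors*. If $v\notin Z'$, then $I(v)$ lies in the interior of one sector, and all tree neighbours of $v$ label positions of that sector. If $v\in Z'\setminus Z$ labels a position of a sector, then $I(v)$ contains a cut position, and hence contains an end of that sector. So every label from $Z'$ in a sector is a $Z$-label of its arc or lies on one of the root paths of its two ends. The low ones are therefore covered by a connected set of size at most $3s$.

If the first and last chords of a pair differ, they enclose two intervals, one in each arc. No chord leaves the union of these intervals. Thus both intervals are sectors, and their labels outside $Z'$ form a lens. Its neighbours lie among the $Z$-labels of two arcs and on four root paths. This set is connected through the first chord and has size at most $2(s+1)+4D\le8D$.

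The labels outside $Z'$ of each remaining sector form a plain cell. A shallow chord with an end in the interior of such a sector has its other end in the same arc. It cannot pass over a cut position, since it would cross a chord leaving the arc. So it stays in the sector. All three properties follow. ∎

**Lemma 8.** In the setting of Lemma 7, let $F$ be any subgraph of $R$. Let $V$ be connected in $F$, with $\emptyset\ne N(V)\subseteq Z$ and $|N[V]|\le D$. Suppose that a component $V'$ of $F[V\setminus Z']$ satisfies $|N[V]|-|N[V']|<s$. Then $V'$ lies in one cell. Moreover, $N(V)$ is covered by one connected set of size at most $4s$ if this cell is plain, and by two such sets if it is a lens.

*Proof.* All of $N[V]$ is shallow, so $V'$ lies in one cell. From each $z\in N(V)$, follow a path through $V$ towards $V'$, and stop at its first vertex $z'$ in $N[V']$. Then $z'\in N(V')\subseteq Z'$. The earlier vertices of all these paths lie in $N[V]\setminus N[V']$, so there are fewer than $s$ of them in total. Hence every $z'$ is low. Add the paths to the sets in Lemma 7(2). ∎

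A *piece* is a subset of $V(F)\setminus Z_0$ that is connected in $F$. A piece $W$ is *$h$-thin* if $N(W)$ is covered by two connected sets, each of size at most $h$.

**Lemma 9.** Let $h\ge8c+12$, and let $Z\supseteq Z_0$ be connected with $|Z|\ge h$. One can compute a connected $Z^+\supseteq Z$ of size $O_c(|Z|)$ with the following property. In every $c$-taut $F$, every $h$-thin piece $W$ with $N(W)\subseteq Z$ can be split into $(h/2)$-thin pieces by deleting a subset of $Z^+$.

*Proof.* Put
$$a=2c+2,\quad s=\lfloor h/8\rfloor,\quad D=4ah,\quad b=8(c+1)D,\quad D'=2b+3D.$$
Apply Lemma 7 with parameters $(s,D)$ for $r=\lceil D/s\rceil$ rounds, obtaining $Z=Z^0\subseteq\dots\subseteq Z^r$. Then apply it with $(s,D')$ for $\lceil D'/s\rceil$ further rounds, obtaining $Z^+$. There are $O_c(1)$ rounds, and each multiplies the size by $O_c(1)$.

**Step 1.** We split $W$, using $Z^r$, into pieces $V$ that are $(h/2)$-thin or satisfy $|N[V]|\le D'$.

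We may assume that $N(W)\neq\emptyset$. Cover $N(W)$ by connected sets $C_1,C_2$ of size at most $h$, possibly equal, that both meet $N(W)$. Let $d$ be their distance. By (2),
$$|W|\le d-1+ah.\tag{3}$$
If $d<2b+2D$, then $|N[W]|\le D'$. So assume that $d\ge 2b+2D$.

Let $L_i$ be the set of vertices of $W$ at distance $i$ from $C_1$. The layers $L_1,\dots,L_{d-1}$ are nonempty. By (3), any $ah+1$ of them include a singleton. Choose such layers $L_i=\{x\}$ and $L_j=\{y\}$ with $i\le ah+1$ and $j\ge d-ah-1$. Put
$$W_1=\bigcup_{t\le i}L_t,\qquad P=\bigcup_{i<t<j}L_t,\qquad W_2=\bigcup_{t\ge j}L_t.$$
The sets $W_1$, $W_2$ and $P\cup\{x,y\}$ are connected in $F$, and $N(P)=\{x,y\}$. In $F-P$, the closed neighbourhoods of $W_1$ and $W_2$ have size at most $D$.

*Every block of $F[P\cup\{x,y\}]$ has at most $4c+6\le h/2$ vertices.* Indeed, by (2) this graph has at most $\operatorname{dist}(x,y)+2c+3$ vertices. This exceeds the number of values that $\operatorname{dist}(x,\cdot)$ takes on it by at most $2c+2$. In a block with $u$ vertices, every non-extreme value occurs at least twice. Hence $u/2-1\le2c+2$.

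We now choose a set $Q_1\subseteq Z^r$ that is contained in a connected set of size at most $h/2$. If $x\in Z^r$, take $Q_1=\{x\}$. Otherwise let $V_0=W_1$, and for $t\ge1$ let $V_t$ be the component of $x$ in $F[W_1\setminus Z^t]$. For some $t<r$, the closed neighbourhood in $F-P$ shrinks by less than $s$ from $V_t$ to $V_{t+1}$. Apply Lemma 8 in $F-P$.

- If the cell containing $x$ is plain, take $Q_1=N_{F-P}(V_t)$.
- If it is a lens, then by (2) and Lemma 7(3) it contains at most $b$ vertices of $F$. So the vertices of $Z^r\cap P$ within distance $b$ of $x$ separate $x$ from $y$ in $F[P\cup\{x,y\}]$. Let $Q_1$ be a minimal separating subset. A minimal separator lies in a single block, so the required connected set exists.

Choose $Q_2$ in the same way from $y$ and $W_2$. Take the first singleton layer after $L_{i+b}$ and the last one before $L_{j-b}$. These two layers and those between them form a connected subgraph of $F$ that avoids $Q_1\cup Q_2$. Let $M$ be the component of $W-Q_1-Q_2$ containing it.

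Either $M$ avoids $W_1$, or $M\cap W_1\subseteq V_t$ and $Q_1=N_{F-P}(V_t)$. The same holds at the other end. Thus $N(M)\subseteq Q_1\cup Q_2$, and $M$ is $(h/2)$-thin. By (3), $|W\setminus M|\le2b+2D$. So every other component $V$ has $|N[V]|\le D'$.

**Step 2.** Go through the remaining rounds, leaving $(h/2)$-thin pieces untouched. From each other piece $V$, delete all vertices of the set $Z'$ produced in the round. By Lemma 8, every resulting component $V'$ has $|N[V']|\le|N[V]|-s$. After $\lceil D'/s\rceil$ rounds, only $(h/2)$-thin pieces remain. ∎

*Proof of Theorem 6.* The components of $F-Z_0$ are $|Z_0|$-thin. Start with $h=|Z_0|$ and apply Lemma 9 repeatedly, replacing $h$ by $\lfloor h/2\rfloor$, until $h<8c+12$. There are at most $\log_2|Z_0|$ applications, and each multiplies $|Z|$ by a constant. Take $m_0=16c+24$. ∎

## 4. Disc graphs

Let $(H,T)$ be drawn in a disc $\Delta$. Theorem 2 is trivial for $T=\emptyset$, so assume that $T\ne\emptyset$.

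The *faces* of a graph drawn in $\Delta$ are the components of its complement in $\Delta$. A face is *outer* if it meets $\partial\Delta$, and *inner* otherwise. The *radial graph* $R$ is the vertex–face incidence graph of $H$. It is connected and planar, and we call its vertices *nodes*. Let $Z_0$ consist of $T$ and the outer faces. It is connected in $R$, and $|Z_0|\le2|T|$.

For $S\subseteq V(H)$, let $R_S$ be the radial graph of $H-S$. It arises from $R$ by contracting each component of the subgraph induced by the faces and $S$. Let $\pi_S$ be the contraction map.

Fix $S$. Call a node *soft* if it is a face or belongs to $S$, and *free* otherwise. Let $F$ be a subgraph of $R$ containing the nodes of $Z_0$. A set $S'\subseteq V(H)$ *accommodates* $F$ if there is a map $\varphi:V(F)\to V(R_{S'})$ that

- sends soft nodes to faces,
- sends adjacent nodes to equal or adjacent nodes, and
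- agrees with $\pi_{S'}$ on $Z_0$.

These conditions force $S\cap T\subseteq S'$. They also force adjacent soft nodes to have the same image.

**Lemma 10.** There is an absolute constant $c_0$ such that the following holds. Let $J$ be a context and let $S\subseteq V(H)$ be a solution of $J\cup H$. Then some subgraph $F$ of $R$ containing $Z_0$ has both properties below.

**(W1)** For every $U\subseteq V(F)\setminus Z_0$, the graph $F_U$ formed by $U$ and its incident edges in $F$ is a union of at most $c_0|N_F(U)|$ edge-disjoint paths, called *threads*. The internal nodes of threads are soft nodes of $U$ of degree two in $F$.

**(W2)** Every $S'$ that accommodates $F$ is a solution of $J\cup H$.

If $T\subseteq S$, the edgeless graph on $Z_0$ works. So assume that $T\not\subseteq S$ and put $J'=J-S$. In Sections 4.1–4.3, "terminal" means a vertex of $T\setminus S$.

### 4.1 Constructing $F$

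We first simplify $H-S$. Suppose that the boundary of a closed disc $\delta\subseteq\Delta$ meets the current graph and $\partial\Delta$ only in at most two vertices, and that its interior contains a vertex or two edges. Erase the interior. If it contained a path joining the two vertices, join them by one edge inside $\delta$. Repeat as long as possible, and call the result $A$.

The graph $J'\cup A$ is a minor of $(J\cup H)-S$, so it is planar. Each step discards the faces inside $\delta$. It preserves the other faces, their intersections with $\partial\Delta$, and their incidences with surviving vertices. We therefore regard faces of $A$ as faces of $H-S$.

A violation of any of the following would allow a further step.

- **(A1)** Every component of $A$ contains a terminal.
- **(A2)** A nonterminal vertex has degree at least three, and has at most one corner in each face.
- **(A3)** Two outer faces share at most two nonterminal vertices. (Given three, a curve through two of them encloses the third.)
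- **(A4)** Everything drawn inside the outer cycle of a 2-connected block belongs to that block.

Call the cycles in (A4) *rims*. The inner faces are exactly the faces inside rims. Call a vertex *outer* if it is incident with an outer face. A *hub* is a terminal, or a vertex incident with at least two outer faces. By (A2), an outer vertex that is not a hub has exactly one outer corner. So it lies on a rim and has no edges outside that rim.

The *contacts* of an inner face $f$ are the hubs incident with $f$, and the outer faces that share a non-hub vertex with $f$. We *keep* all outer faces. For each occurring contact set of size at least two, we also keep one inner face with that contact set. For each kept inner face $f$ and each outer face $g$ among its contacts, choose a shared non-hub vertex $u_{fg}$, called a *link*.

For each kept face $f$, take a minimal tree $F_f$ in $R$ that contains

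- the hubs incident with $f$,
- the links chosen for pairs involving $f$, and
- the nodes of $Z_0\cap\pi_S^{-1}(f)$,

such that these hubs and links are leaves and all other nodes lie in the connected set $\pi_S^{-1}(f)$.

Let $F$ be the union of these trees. It contains $Z_0$, its soft nodes induce a forest, and all its nodes outside $Z_0$ have degree at least two.

### 4.2 Proof of (W1)

Contract the soft part of each $F_f$ to a node $f$. This gives a simple planar graph $\Pi$. Contracting each link into its unique outer face gives a planar graph $\Pi'$. In $\Pi'$, the neighbours of a kept inner face are exactly its contacts.

Let $m=|N_F(U)|$. Call a node of $\Pi$ *marked* if its preimage in $F$ meets $N_F(U)$, and *covered* if its preimage lies in $U$. Every node whose preimage meets $N_F[U]$ is marked or covered. At most $m$ nodes are marked. Outer faces and terminals are never covered. We count the covered nodes.

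- A covered hub is adjacent in $\Pi$ to at least two outer faces, all of them marked. By Fact 2 and (A3), there are $O(m)$ covered hubs.
- Every contact of a covered face is a marked node, a covered hub, or the outer face of a marked link. There are $O(m)$ such nodes. Kept inner faces have distinct contact sets, so Fact 2 in $\Pi'$ shows that there are $O(m)$ covered faces.
- Distinct covered links give distinct edges of $\Pi'$ between marked or covered faces. So there are $O(m)$ covered links.

Each edge of $F_U$ at a free node gives a different edge of $\Pi$ between marked or covered nodes. Hence there are $O(m)$ such edges. Deleting the free nodes from $F_U$ leaves a forest. Each node of degree at most one in this forest lies in $N_F(U)$ or is an end of one of those edges.

Splitting $F_U$ at $N_F(U)$, at free nodes and at nodes of degree at least three therefore gives $O(m)$ threads. ∎

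### 4.3 Proof of (W2)

Let $\varphi$ show that $S'$ accommodates $F$. Let $B$ be $H-S'$ with the terminals in $S'$ put back as isolated vertices. It suffices to prove that $J'\cup B$ is planar. We will pull $B$ back along a map of the disc and apply Lemma 4.

**Extending $\varphi$.** The map $\varphi$ assigns a face $\varphi(f)$ to each kept face $f$. Give any other face with at least two contacts the image of the kept face with the same contacts. If the only contact of $f$ is an outer face $g$, put $\varphi(f)=\varphi(g)$. If its only contact is a hub, use the image of an outer face at that hub.

Now the images of a hub and an incident face are equal or adjacent. Also, whenever an outer face $g$ is a contact of $f$, some node $z_{fg}$ of $R_{S'}$ is equal or adjacent to both $\varphi(f)$ and $\varphi(g)$.

**An auxiliary graph.** Inside each rim, subdivide the chords. Contract each component of the interior to one vertex, a *centre*, and discard loops and duplicate edges. The rim now encloses only stars, and the remaining faces are faces of $A$ with at least one contact.

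Next, let $u$ be a non-hub vertex of a rim, with outer face $g$. Let $e_1,\dots,e_r$ be its edges to centres, in order, and let $f_0,\dots,f_r$ be its inner faces. Replace $u$ by a path $u_1\dots u_{2r}$ along the rim. Replace each $e_i$ by two edges from the same centre to $u_{2i-1}$ and $u_{2i}$. Map each new triangular face to $\varphi(g)$, and put
$$\varphi(u_{2i-1})=z_{f_{i-1}g},\qquad\varphi(u_{2i})=z_{f_ig}.$$
Do this for every such $u$, and call the result $A_1$. The map $\varphi$ is now defined on all faces and outer vertices of $A_1$. It sends incident pairs to equal or adjacent nodes.

The graph $J'\cup A_1$ is planar. Only the splitting needs checking, and we apply Fact 1 to one rim at a time. The stars inside the rim do not overlap each other, since they are drawn on the same side of it. All other bridges attach only at hubs, so splitting non-hubs creates no overlap with them. Each bridge remains planar together with the rim.

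**A system of curves.** By (A1), every face of $A_1$ is bounded by one closed walk of $A_1\cup\partial\Delta$. Choose a point in each face. Join it, by internally disjoint curves, to every corner of the face at an outer vertex, and to the midpoint of every arc of $\partial\Delta$ in the face. Let $\Gamma$ be the union of these curves and $\partial\Delta$.

*Claim.* Let $A'$ be a graph drawn in $\Delta$ that contains the terminals and meets $\Gamma$ only in vertices located at outer vertices of $A_1$. Then $J'\cup A'$ is planar.

The curves divide each face into sectors. The base of a sector is half a boundary arc, an edge between outer vertices, or a two-edge path through a centre. Gluing sectors along their bases shows that every region of $\Delta\setminus\Gamma$ is of one of three kinds:

1. a sector that touches just one outer vertex;
2. a disc around one edge, whose only outer vertices are the ends of that edge;
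3. a region around one star, inside its rim, whose only outer vertices are the leaves of that star.

Take a planar embedding of $J'\cup A_1$. The edges at a centre occur in the cyclic order of their ends on the rim, up to reversal, because a wheel has a unique embedding. So we can thicken each star to a disc and redraw in it the corresponding part of $A'$. We do the same for edges between outer vertices. Parts of the first kind are planar and attach at no more than one vertex. This proves the claim.

**Pulling back $B$.** Take $\Delta$ to be a convex polygon and all drawings to be polygonal. Define $h:\Gamma\to\Delta$ as follows.

- On $\partial\Delta$, $h$ is the identity.
- A nonterminal outer vertex $u$ goes to $\varphi(u)$ if that is a vertex, and to an interior point of the face $\varphi(u)$ otherwise.
- The curves in a face $f$ go to curves in $\varphi(f)$ that avoid $B$, except at their ends at outer vertices.

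This is possible by the incidence property of $\varphi$ and because $\varphi=\pi_{S'}$ on $Z_0$.

Extend $h$ to a piecewise linear map $\Delta\to\Delta$ by triangulating finely and choosing the images of the remaining vertices in general position. Then $h$ is finite-to-one, and the preimage of each open edge of $B$ is a union of disjoint arcs and circles. Let $A'$ have vertex set $h^{-1}(V(B))$ and these arcs as edges, ignoring circles and loops. By the claim, $J'\cup A'$ is planar.

For an edge $e$ of $B$, let $\kappa(e)$ be the set of edges of $A'$ in its preimage. For a vertex $v$ of $B$, define $\kappa(v)$ as follows.

- Suppose that $v$ is not a terminal. For $x\in h^{-1}(v)$, consider the winding number around $v$ of the image of a small circle around $x$. For every edge $e$ at $v$, this number has the same parity as the degree of $x$ in $\kappa(e)$. Let $\kappa(v)$ consist of those $x$ for which it is odd. The winding numbers sum to 1, since $h$ fixes $\partial\Delta$. So $|\kappa(v)|$ is odd.
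- Suppose that $v$ is a terminal, and put $\kappa(v)=\{v\}$. A small half-circle around $v$ maps to a path that crosses each edge at $v$ an odd number of times. A small circle around any other preimage maps to a loop in $\Delta\setminus\{v\}$, which has winding number zero around $v$.

Let $\psi=h$ on $V(A')$, and extend $\psi$ and $\kappa$ by the identity on $J'$. Lemma 4 shows that $J'\cup B$ is planar. This completes the proof of Lemma 10. ∎

### 4.4 Proof of Theorem 2

Delete from $J$ the vertices of the given solution that lie outside $H$. Let $S$ be a smallest solution of $J\cup H$ contained in $V(H)$, and take $F$ from Lemma 10.

**$F$ is $(3c_0+1)$-taut.** Let $U,Q$ be as in (2), and put $m=|N_F(U)|$. If $m=0$, then $U=\emptyset$ by (W1). Otherwise shrink $Q$ to a tree that contains $N_F(U)$ and has all its leaves there. Since $R$ is bipartite, counting the edges of this tree gives $|Q\cap V(H)|\le(|Q|+m)/2$.

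The set $S'=(S\setminus U)\cup(Q\cap V(H))$ accommodates $F$: map $U$ to the face containing $Q$, and use $\pi_{S'}$ elsewhere. By (W2) and the minimality of $S$, we get $|S\cap U|\le(|Q|+m)/2$.

The internal nodes of a thread alternate between faces and vertices of $S$. Hence
$$|U|\le2|S\cap U|+3c_0m\le|Q|+(3c_0+1)m.$$

**The set $Z^*$.** Take $Z$ and $m_0$ from Theorem 6 with $c=3c_0+1$. A *scheme* is a multigraph with at most $c_0m_0$ edges and no isolated vertices. Some of its vertices are pinned to distinct nodes of $Z$. Each other vertex is labelled *face*, *free* or *deleted*.

A *realization* maps the vertices of the scheme injectively to nodes of $R$. It respects the pins, sends vertices labelled *face* to faces, and sends the other unpinned vertices to vertices of $H$. It also maps each edge to a path of $R$ between the images of its ends. These paths may intersect. The realization *deletes* the images of the vertices labelled *deleted*, and all vertices of $H$ internal to its paths. Its *cost* is the number of these deletions, counted with multiplicity.

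There are $\operatorname{poly}(|Z|)$ schemes. For each one, find a cheapest realization by trying all placements of its boundedly many vertices and using shortest paths. Retain it if its cost is at most $|T|$. Let $Z^*$ consist of $Z\cap V(H)$ and all vertices deleted by retained realizations. This set has size $\operatorname{poly}(|T|)$ and does not depend on $J$ or $S$.

**Correctness.** The set $T$ is a solution of $J\cup H$, because $J-T$ and $H-T$ are planar. Hence $|S|\le|T|$.

Take $Y$ for $F$ from Theorem 6. For each component $W$ of $F-Y$, the threads of $F_W$ realize a scheme pinned at $N_F(W)$, at cost $|S\cap W|\le|T|$. Let $S'$ consist of $S\cap Y$ and, for each $W$, the vertices deleted by the retained realization of this scheme. Then $S'\subseteq Z^*$ and $|S'|\le|S|$.

Map $Y$ by $\pi_{S'}$. Map each other thread end to the $\pi_{S'}$-image of its new placement. All faces on the new path of a thread lie in one face of $H-S'$; map the internal nodes of the thread to that face. This shows that $S'$ accommodates $F$. By (W2), $S'$ is a solution. ∎

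## 5. Planar graphs with arbitrary terminals

Call $(H,T)$ and $(H',T)$ *$k$-equivalent* if, in every context, solutions of size at most $k$ convert in both directions in polynomial time without growing.

**Proposition 11.** Given $k$ and a planar boundaried graph $(H,T)$, one can compute a $k$-equivalent plane graph $(H',T)$, a set $Z$ with $T\subseteq Z\subseteq V(H')$ and $|Z|\le\operatorname{poly}(k+|T|)$, and a graph $H''$, such that:

1. In every context, any solution can be changed within $V(H')$, without growing, so that it avoids $H'-Z$.
2. $Z$ lies in a single face of $H'-Z$.
3. $(H'',Z)$ is planarity-equivalent to $(H',Z)$ and has $O(|Z|+1)$ vertices.

We first give a reduction for long families of nested cycles. A *nest* in a plane graph is a sequence of cycles $C_1,\dots,C_M$ bounding increasing discs, any two of which intersect in the same set $V_0$, where $|V_0|\le1$. Let $H[i,j]$ be the subgraph in the closed region between $C_i$ and $C_j$.

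The nest is a *tube* if $H[1,M]$ has no terminal outside $V_0$. Its *width* is the maximum number of disjoint $C_1$–$C_M$ paths in $H[1,M]$. A vertex of $V_0$ counts as one such path.

**Lemma 12.** Consider a tube with $M=12k+7$ cycles and width at least three, and fix a maximum family of disjoint paths across it. Let $e$ be an edge of the middle cycle on none of these paths, chosen incident with $V_0$ if $V_0\ne\emptyset$. Then $H-e$ is $k$-equivalent to $H$.

*Proof.* Let $G=J\cup H$. Every solution of $G$ is a solution of $G-e$. Conversely, let $S$ be a solution of $G-e$ with $|S|\le k$. If $S$ meets $V_0$, it is a solution of $G$. So assume that it does not.

Let $Q\cup V_0$ be a minimum $C_1$–$C_M$ separator in $H[1,M]$, where $Q\cap V_0=\emptyset$. On each side of the middle cycle there are $2k+1$ consecutive triples of cycles. So we can choose $H[a-1,a+1]$ before the middle cycle and $H[b-1,b+1]$ after it such that both avoid $S$, and both also avoid $Q$ if $|Q|\le k$.

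Let $\Omega$ be the set of vertices strictly between $C_{a+1}$ and $C_{b-1}$. It contains an end of $e$. Call a $C_{a+1}$–$C_{b-1}$ path in $G-V_0$ *inner* if its interior lies in $\Omega$, and *outer* if it avoids $\Omega$.

*Case 1: $G-e-S$ has an inner path.* We show that it has no outer path. Three paths of the family cross $H[a-1,a+1]$. Take the interiors of three such crossings, using the vertex of $V_0$ as one of them if it exists. These three sets are pairwise joined by arcs of $C_a$. Each is adjacent to $C_{a-1}-V_0$ and to $C_{a+1}-V_0$. An outer path, together with $C_{b-1}-V_0$ and the inner path, would join the last two sets and complete a $K_5$ minor. Put $S_1=S\setminus\Omega$.

*Case 2: $G-e-S$ has no inner path.* Then $S\cap\Omega$ meets every nontrivial path of the family, so $|Q|\le|S\cap\Omega|\le k$. Put $S_1=(S\setminus\Omega)\cup Q$. An outer path must run from $C_{a+1}$ to $C_1$, and from $C_M$ to $C_{b-1}$, inside the tube. So $G-S_1$ cannot have both an inner and an outer path, since they would give a path across the tube avoiding $Q\cup V_0$.

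In both cases $|S_1|\le|S|$, the graph $G-S_1-\Omega$ is planar, and $G-S_1$ lacks one of the two kinds of path. We restore $\Omega\setminus S_1$ using the following consequence of Fact 1.

> (†) Let $(C,C')$ be $(C_a,C_{a+1})$ or $(C_b,C_{b-1})$. Enlarge a planar graph containing both cycles by vertices and edges that attach only to $C'$. The bridge of $C$ containing $C'-V_0$ keeps its attachments, and each new bridge has at most one attachment. So the enlarged graph is planar, provided these bridges are planar together with $C$.

If there is no inner path, each component of $G[\Omega\setminus S_1]$ attaches only to $C_{a+1}$ or only to $C_{b-1}$. Apply (†) once on each side. The relevant bridges lie in the planar graph $H[a,b]$.

If there is no outer path, write $G-S_1-\Omega=G_L\cup G_R$. Here $G_L$ is induced by $V_0$ and the component of $G-S_1-\Omega-V_0$ containing $C_{a+1}-V_0$, and $G_L$ and $G_R$ share only $V_0$. By (†) at $C_a$, the graph $G_L^+=G_L\cup(H[a+1,b]-S_1)$ is planar. By (†) at $C_b$, so is $G_R\cup G_L^+=G-S_1$, since the relevant bridges lie in $G_L^+$. ∎

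*Proof of Proposition 11.* If $T=\emptyset$, take everything to be empty. Otherwise put $M=12k+7$, $L=2M+\gamma(4)+1$ and $p=L(|T|+1)$.

**Reduction.** Whenever a terminal-free set with at most four neighbours has more than $\gamma(4)$ vertices, shrink it by Lemma 5. Such sets can be found by enumerating their neighbourhoods, and the replacement keeps $H$ planar.

When no such set exists, embed $H$. Any nest of $p$ cycles contains a tube of $L$ cycles. Its first $M$ cycles or its last $M$ cycles form a tube of width at least three. Otherwise two separators of size at most two would cut off a terminal-free set with more than $\gamma(4)$ vertices. So whenever we find a nest of $p$ cycles, we can delete an edge by Lemma 12 and start again. Each step decreases $(|V(H)|,|E(H)|)$ lexicographically, so there are polynomially many steps.

Let $R$ be the radial graph of the current embedding. We look for nests in two ways.

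- If a node is at distance more than $2p$ from the unbounded face, the outerplanarity layers give $p$ disjoint nested cycles.
- Let $f,f'$ be distinct faces at a vertex $v$. Split $v$ into two vertices along a corner of $f$ and a corner of $f'$. If $p$ internally disjoint paths join the two copies, they give a nest with $V_0=\{v\}$. Otherwise a set $K$ of fewer than $p$ vertices separates the copies. Then no cycle of $H-K$ separates the two corners. So $R-v$ has an $f$–$f'$ path whose vertices from $H$ all lie in $K$.

When the process stops, we have a plane graph $H'$ whose radial graph $R$ has diameter at most $4p$. Moreover, any two faces at a vertex $v$ are at distance at most $2p$ in $R-v$.

**Cutting into discs.** Take a tree in $R$ that contains $T$, has at least one edge, and has $O(p|T|)$ nodes. For each vertex $v$ of $H'$ on this tree, join consecutive tree neighbours of $v$ by shortest paths in $R-v$. The resulting connected graph $\tau$ has $O(p^2|T|)$ nodes, and no vertex of $H'$ is a cut vertex of $\tau$.

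Draw $\tau$ together with $H'$. The boundary walk of each face of $\tau$ visits each vertex of $H'$ at most once. So $\tau$ splits $H'$ into disc graphs that meet only in their terminals, and these have $O(p^2|T|)$ terminals in total. Apply Theorem 2 to each of them.

Let $Z$ be the union of $T$ and the resulting sets. Changing a solution in one disc at a time proves (1). Connect $Z$ by shortest paths in $R$, and add to $Z$ the vertices of $H'$ on these paths. This gives (2).

**Compressing.** Make the face of $H'-Z$ containing $Z$ the unbounded face, and let $O$ be the set of its vertices. Each component of $H'-Z-O$ has all its neighbours on one cycle of the outerplane graph $H'[O]$. By Fact 1, contracting such a component to a vertex preserves the planarity-equivalence class of $(H',Z)$.

After these contractions, deleting $Z$ leaves a 2-outerplanar graph, which has treewidth at most 5 [1]. Apply Fact 5 and group the resulting components by their neighbourhoods. By Fact 2 there are $O(|Z|)$ groups, each with at most 12 neighbours. Replace each group by Lemma 5 to obtain $H''$. ∎

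## 6. Proof of Theorem 1

We use two results of Jansen and Włodarczyk.

**Fact 6** [9, Proposition 4.16 and Lemma 5.2]. In polynomial time, one can either decide $(G,k)$ or find an equivalent instance with no larger parameter, together with a tree decomposition of width $O(k^{36})$ and a solution $X_0$ of size $O(k^{37})$.

**Fact 7** [9, Lemma 5.1]. Suppose we are given a tree decomposition with bags of size at most $t$, an integer $q$, and a polynomial-time testable family of vertex sets that is closed under supersets. One can compute either $q+1$ disjoint connected members of the family, or at most $qt$ vertices meeting all its connected members.

Apply Fact 6, and write $(G,k)$ for the new instance. Size bounds below refer to the original parameter.

**Making the components planar.** We construct $X_0\subseteq X_1\subseteq X_2\subseteq X_3$. Call a connected set $C$ disjoint from $A$ *$A$-bad* if either

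- $|A|=3$ and $A\subseteq N(C)$, or
- $|A|\le2$ and $G[C\cup A]$ is nonplanar.

For $i=1,2,3$ and each $A\subseteq X_{i-1}$ with $|A|\le3$, apply Fact 7 to the $A$-bad sets in $G-X_{i-1}$, with $q=k+2$. If it returns $k+3$ disjoint sets, then every solution of size at most $k$ meets $A$. Otherwise include the returned hitting set in $X_i$. The set $X=X_3$ has size $\operatorname{poly}(k)$.

Let $S$ be a solution with $|S|\le k$. By construction,
$$G-X_i\text{ has no $A$-bad set whenever }A\subseteq X_{i-1}\setminus S.\tag{4}$$
For a component $C$ of $G-X$, let $C^+=N[C]\setminus X_2$, which is connected. Let $A=(N(C)\cap X_2)\setminus S$. Then
$$|A|\le2\quad\text{and}\quad G[C^+\cup A]\text{ is planar}.\tag{5}$$
The size bound is (4) for $i=3$. For planarity there are three cases.

- If $A$ avoids $X_0$, use the planarity of $G-X_0$.
- If $A\subseteq X_1$, use (4) for $i=2$.
- Otherwise $A=\{x,z\}$ with $x\in X_0$ and $z\notin X_1$. Apply (4) for $i=1$ to $\{x\}$ and the connected set $C^+\cup\{z\}$.

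**Bounding the number of components.** Mark components $C$ of $G-X$ as follows, marking all candidates when there are too few.

- For each $B\subseteq X$ with $|B|\le3$, mark $2|X|+k+3$ components with $B\subseteq N(C)$.
- For each $B\subseteq X$ with $|B|\le2$, mark $k+1$ components with $B\subseteq N(C)$ for which $G_{C,B}$ is nonplanar. Here $G_{C,B}$ is $G[C\cup B]$, with an edge added on $B$ if $|B|=2$.

Let $G^-$ be $G$ without the unmarked components. We claim that every solution $S$ of $G^-$ with $|S|\le k$ is a solution of $G$.

Let $C$ be unmarked and put $B=N(C)\setminus S$. If $|B|\ge3$, three marked components avoiding $S$ give a $K_{3,3}$ minor in $G^--S$. So $|B|\le2$. If $|B|=2$, then at least $2|X|+3$ marked components avoid $S$ and are adjacent to both vertices of $B$. By Fact 2, at least three of them have neighbourhood exactly $B$ in $G^--S$. Each of these can be contracted to an edge on $B$.

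If $G_{C,B}$ were nonplanar, some marked component avoiding $S$ would have the same property. This would give a nonplanar minor of $G^--S$, with another component supplying the edge on $B$. So $G_{C,B}$ is planar. We can therefore add $C$ back by a clique-sum of order at most two, which preserves planarity. Adding the unmarked components one at a time proves the claim.

**The compressed instance.** Consider each marked $C$ and each $A\subseteq N(C)\cap X_2$ satisfying (5). Apply Proposition 11 to $H_{C,A}=G[C^+\cup A]$, with the vertices outside $C$ as terminals. Record $k$, $G[X]$, $X_2$, the sets $N(C)$ and all pairs $(H''_{C,A},Z_{C,A})$. This takes $\operatorname{poly}(k)$ bits.

Ask whether there is a set $S_2\subseteq X_2$ satisfying both conditions below.

1. For every marked $C$, a pair is recorded for $A_C=(N(C)\cap X_2)\setminus S_2$.
2. The graph $(G[X]-S_2)\cup\bigcup_C H''_{C,A_C}$ has a solution of size at most $k-|S_2|$ inside $X\cup\bigcup_C Z_{C,A_C}$.

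When condition 1 holds, we have
$$G^--S_2=(G[X]-S_2)\cup\bigcup_C H_{C,A_C}.$$
Replace each $H_{C,A_C}$ by $H'_{C,A_C}$, and then use Proposition 11(1) and (3). This shows that condition 2 is equivalent to $\operatorname{mvp}(G^--S_2)\le k-|S_2|$. So a positive answer implies $\operatorname{mvp}(G)\le k$. Conversely, if $S$ is a solution of $G$ with $|S|\le k$, then $S_2=S\cap X_2$ satisfies condition 1 by (5), and hence condition 2.

The question belongs to NP and has size $\operatorname{poly}(k)$. Since Vertex Planarization is NP-complete [10], the question reduces to an equivalent instance of Vertex Planarization of size $\operatorname{poly}(k)$. ∎

## 7. Proof of Theorem 3

We use two further results from [9].

**Fact 8** [9, Propositions 4.16 and 5.7]. In polynomial time, one can find an optimal solution of $G$, or conclude that $\operatorname{mvp}(G)>k$, or compute a graph $G_1$, a set $X\subseteq V(G_1)$ and an integer $\ell\ge0$ such that:

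- $G_1[N[C]]$ is planar for each component $C$ of $G_1-X$;
- $|X|$ and the number of such components with at least three neighbours are at most $\operatorname{poly}(k)$;
- if $\operatorname{mvp}(G)\le k$, then $\operatorname{mvp}(G_1)\le\operatorname{mvp}(G)-\ell$;
- a solution $S_1$ of $G_1$ with $|S_1|+3\ell\le k$ lifts to a solution of $G$ of size at most $|S_1|+3\ell$.

**Fact 9** [9, Lemma 8.10]. Let $D$ be a connected set, and suppose that $G[N[D]]$ is given with a plane embedding in which $N(D)$ lies in the outer face of $G[D]$. One can compute a planar replacement for $D$ with $\operatorname{poly}(k+|N(D)|)$ marked vertices, such that each component of the unmarked new vertices has at most 32 neighbours. Solutions disjoint from $D$ remain solutions. Solutions of the new graph of size at most $k$ lift without growing.

The first two outcomes of Fact 8 are trivial to handle, so consider the third. Apply Proposition 11 to $(G_1[N[C]],N(C))$ for each component $C$ with at least three neighbours. Some optimal solution of the resulting graph avoids all the graphs $H'-Z$.

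By Fact 2, only $\operatorname{poly}(k)$ components of these graphs $H'-Z$ have at least three neighbours. By Proposition 11(2), Fact 9 applies to each of them. After applying it, we have a set of $\operatorname{poly}(k)$ vertices whose deletion leaves planar components with at most 32 neighbours each. Group these components by neighbourhood and apply Lemma 5.

The result is a graph $G'$ on $\operatorname{poly}(k)$ vertices. If $\operatorname{mvp}(G)\le k$, then $\operatorname{mvp}(G')\le\operatorname{mvp}(G)-\ell$. Solutions of $G'$ of size at most $k$ lift to $G_1$ without growing.

Given a solution $S'$ of $G'$, lift it to $G$ if $|S'|+3\ell\le k$, and otherwise return $V(G)$. In either case the capped cost is at most $\min(|S'|,k+1)+3\ell$. If $\operatorname{mvp}(G)>k$, every solution has optimal capped cost. Otherwise, for a $\beta$-approximate $S'$, the capped cost is at most
$$\beta(\operatorname{mvp}(G)-\ell)+3\ell\le\max(\beta,3)\operatorname{mvp}(G).$$
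This proves Theorem 3. ∎
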